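# A noncommutative rational function has at most one eigenvalue relation

Claude

*Autonomous unpublished manuscript*

**Abstract.** In characteristic zero, the eigenvalues of a nonconstant noncommutative rational function on large matrices satisfy at most one independent algebraic relation. This answers an open question recorded by Klep and Volčič. When a relation exists, it comes from the group law of $\mathbb G_a$, $\mathbb G_m$ or an elliptic curve. As a consequence we determine all commutative subfields and centralizers of the free skew field up to isomorphism.

## 1. Results

Let $k$ be a field of characteristic zero, and let $\mathbb F$ be the free skew field over $k$ on $x_1,\dots,x_d$, where $d\ge2$. Let $f\in\mathbb F\setminus k$, and let $C(f)$ be its centralizer. For large $n$ we can evaluate $f$ at a tuple $\Xi$ of generic $n\times n$ matrices. If $\lambda_1,\dots,\lambda_n$ are the eigenvalues of $f(\Xi)$, the number of independent relations among them is
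$$c_n(f)=n-\operatorname{trdeg}_k k(\lambda_1,\dots,\lambda_n).$$
For large $n$, this is also the codimension of the Zariski closure of the image of $f$ in $M_n(k)$.

**Previous results.**

- Brešar and Volčič [BV] proved that the $\lambda_i$ are distinct for large $n$.
- Klep and Volčič [KV] proved that the functions of trace $0$ are the sums of additive commutators, and that those of determinant $1$ are the products of multiplicative commutators. They note that other relations occur. They state as open whether two or more independent relations can persist through all large sizes [KV, §1.2], referring also to [DV, §5.2].
- The bound $c_n\le1$ was known for special classes: group words (Borel [Bo]), Lie polynomials that are not identities of $\mathfrak{sl}_2$ [BGKP], and multilinear polynomials for large $n$ (Vitas [Vi], who determines the image exactly).
- Cohn [Co1] conjectured that $C(f)\cong k(t)$ always. Derksen and Volčič [DV] refuted this by constructing a non-rational centralizer.

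We prove the following.

**Theorem 1.** *For every $f\in\mathbb F\setminus k$, we have $c_n(f)\le1$ for all sufficiently large $n$.*

**Theorem 2.** *Let $k$ be algebraically closed and $f\in\mathbb F\setminus k$. Then $c_n(f)$ is eventually constant. Its eventual value is $1$ if and only if one of the following mutually exclusive conditions holds.*

- **(A)** *$C(f)$ contains a nonconstant element of trace $0$ in all large sizes.*
- **(M)** *$C(f)$ contains a nonconstant element of determinant $1$ in all large sizes.*
- **(E)** *$C(f)$ is the function field of an elliptic curve.*

*Otherwise the image of $f$ is Zariski dense in $M_n(k)$ for all large $n$.*

**Theorem 3.** *For a commutative field $C\supsetneq k$, the following are equivalent.*

1. *$C$ embeds in $\mathbb F$ over $k$.*
2. *$C\cong C(f)$ for some $f\in\mathbb F\setminus k$.*
3. *$C\cong k(t)$, or $C\cong k(E)$ for an elliptic curve $E$ over $k$.*

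The existence of non-rational centralizers is due to [DV]. What is new in Theorem 3 is the exclusion of higher genus and the resulting complete list.

**Corollary 4.** *For large $n$, a nonzero sum of additive commutators has Zariski dense image in $\mathfrak{sl}_n$, and a product of multiplicative commutators other than $1$ has Zariski dense image in $SL_n$. Every nonzero Lie polynomial defines a dominant map $\mathfrak{sl}_n^d\to\mathfrak{sl}_n$ for large $n$.*

*Proof.* The first sentence follows from Theorem 1, since both targets are irreducible hypersurfaces. A Lie polynomial with a linear term is a submersion at $0$. One without a linear term is a sum of commutators, and is unchanged when scalars are added to its arguments. ∎

Polynomial identities of matrices show that the threshold for $n$ must depend on $f$.

**Method.** The strategy comes from Shamovich's work on similarity preserving maps [Sh]. On each matrix level he constructs a function that is unique up to a scalar factor. Direct sums give a scalar cocycle, which he trivializes by fixing one auxiliary summand [Sh, Lemmas 4.10 and 4.11]. In §5 we apply this idea to the conormal line of the image of $f$.

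The required uniqueness up to scalars is Theorem 1. We prove it for prime $n$ by reducing a star product modulo $n$. The use of such products to study noncommutative equations goes back to Makar-Limanov [ML]. The passage from prime sizes to all sizes adapts an argument of [BV].

## 2. Preliminaries

We use the following known facts.

**(F1)** [Am, Co3] The skew field $\mathbb F$ is the universal localization of $k\langle x\rangle$ at the full matrices. Every full matrix is stably associated to a linear one. Every non-invertible full matrix is a product of atoms, that is, of unfactorable non-invertible full matrices. Every $f\in\mathbb F$ has the form
$$f=\rho L^{-1}\gamma,\qquad L=A_0+L_1(x),\qquad L_1(x)=\textstyle\sum_iA_ix_i,$$
with $L$ full and with the row $\rho$, the column $\gamma$ and the $A_i$ over $k$. Any finitely many elements of $\mathbb F$ can be evaluated at $\Xi$ for all large $n$, and evaluation preserves identities (see [BV, §2]).

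**(F2)** (Amitsur [Am]; see [Co2, §§6.2, 7.2]) Let $D$ be a skew field of infinite dimension over its centre, with $k$ central. Then every full matrix is invertible at some point of $D^d$.

**(F3)** (Lewin [Le]) $\mathbb F$ embeds in the Mal'cev–Neumann series field over $k$ of an ordered free group.

**(F4)** [BV, Theorem 2.8] For $f\notin k$ and large $n$, the eigenvalues of $f(\Xi)$ are distinct.

**(F5)** [HKV, Theorem 2.9] Over an algebraically closed field of characteristic zero, if $M$ is an atom, then $\det M(\Xi)$ is an irreducible polynomial for all large $n$.

The next lemma is essentially known [Co1, Sc]. We include a short proof.

**Lemma 2.1.** *For $f\notin k$, the centralizer $C=C(f)$ embeds in $k((z))$ and is finite over $k(f)$.*

*Proof.* Let $v$ be the valuation given by (F3). Its residue field is $k$. After subtracting a scalar from $f$, we may assume $v(f)\ne1$. Then $v(C^\times)$ centralizes a nontrivial element of a free group, so it is infinite cyclic. Expansion in a uniformizer $z\in C$ embeds $C$ in $k((z))$.

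Make $\mathbb F\otimes_k\mathbb F$ a bimodule by $g(a\otimes b)g'=ga\otimes bg'$, and put $\Delta_g(y)=gy-yg$. This bimodule is free over $C\otimes_k C$. It is also free over the domain $k(f)\otimes_k k(f)$, so $\Delta_f$ is injective.

Let $\partial_i:\mathbb F\to\mathbb F\otimes\mathbb F$ be the derivation with $\partial_ix_j=\delta_{ij}\,1\otimes1$. Let $\tau_i$ be the bimodule map $a\otimes b\mapsto ax_i\otimes b-a\otimes x_ib$. Then $\sum_i\tau_i\partial_ig=\Delta_g(1\otimes1)$, because both sides are derivations in $g$ that agree on generators.

If $\partial_if=\Delta_f(y_i)$ for all $i$, then $\sum\tau_iy_i=1\otimes1$, and multiplying the tensor factors gives $0=1$. So some $\partial_if$ is nonzero in $\operatorname{coker}\Delta_f$, which is a free module over $C\otimes_{k(f)}C$.

For $g\in C$, differentiating $fg=gf$ gives $\Delta_g\partial_if=\Delta_f\partial_ig$. Hence some nonzero $y\in C\otimes_{k(f)}C$ satisfies $gy=yg$ for all $g\in C$. The elements $(1\otimes\phi)y$, for $\phi\in\operatorname{Hom}_{k(f)}(C,k(f))$, then form a nonzero ideal of $C$ of finite dimension over $k(f)$. ∎

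Thus $C=k(\Gamma)$ for a smooth projective geometrically integral curve $\Gamma$ with a $k$-point.

Passing to $\bar k$ does not change $c_n=c_n(f)$. **Until §6 we assume that $k$ is algebraically closed**, we fix $f$, and all matrix sizes are large.

**The spectral divisor.** Put $\mathbb M_n=M_n(k)^d$ and $F_n=k(\mathbb M_n)$, and let $\chi_n$ be the characteristic polynomial of $f(\Xi)$. The matrix $f(\Xi)$ lies in the generic division algebra of degree $n$, whose centre is $F_n^{PGL_n}$. So by (F4), $\chi_n$ is irreducible over that centre. Since $PGL_n$ is connected, it fixes each monic factor of $\chi_n$ over $F_n$. Hence $\chi_n$ is irreducible over $F_n$.

It follows that $\Lambda_n=F_n[f(\Xi)]$ is a field, and is the centralizer of $f(\Xi)$ in $M_n(F_n)$. Let $B$ be the integral closure of $k[f]$ in $C$. It is finitely generated, so evaluation gives a homomorphism $B\to\Lambda_n$. This is injective because $\lambda_i\notin k$, so it extends to $C\hookrightarrow\Lambda_n$.

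The $n$ embeddings of $\Lambda_n$ in a splitting field give points $P_1,\dots,P_n$ of $\Gamma$ with $f(P_i)=\lambda_i$. Their sum is a rational map
$$\sigma_n:\mathbb M_n\dashrightarrow\operatorname{Sym}^n\Gamma,$$
whose image has dimension $n-c_n$.

**Lemma 2.2.** *The image of $\sigma_n$ lies in one complete linear system. Hence $c_n\ge\operatorname{genus}(\Gamma)$ for large $n$.*

*Proof.* A rational map from affine space to an abelian variety is constant. Apply this to the composite of $\sigma_n$ with $\operatorname{Sym}^n\Gamma\to\operatorname{Pic}^n\Gamma$. For large $n$, a complete linear system of degree $n$ has dimension $n-\operatorname{genus}(\Gamma)$. ∎

**Conormal elements.** Let $Y$ be a tuple in a central simple algebra, with $L(Y)$ invertible. The differential of $f$ at $Y$ has the form
$$df_Y(V)=-\rho L(Y)^{-1}L_1(V)L(Y)^{-1}\gamma=\sum_{i,l}a_{il}V_ib_l.$$
Call $H$ *conormal* at $Y$ if it is orthogonal to the image of $df_Y$ under the reduced trace form. Equivalently,
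$$\sum_lb_lHa_{il}=0\quad\text{for all }i.\tag{1}$$
The image of $df_Y$ contains $[f(Y),T]=df_Y([Y,T])$ for every $T$. So conormal elements commute with $f(Y)$. These remarks hold in any characteristic.

## 3. Theorem 1 for prime sizes

### 3.1. A star product

Let $K$ be a commutative ring with commuting derivations $D_1,D_2$. Assume either that $\mathbb Q\subset K$, or that $K$ has prime characteristic $p$ and $D_1^p=D_2^p=0$. Define a product on $K((\hbar))$ by
$$a*b=\sum_r\frac{\hbar^r}{r!}\,D_1^r(a)\,D_2^r(b),$$
where $r<p$ in the second case.

Associativity follows from the Leibniz rule and the identity $e^{A+B}=e^Ae^B$ for commuting $A,B$. In the second case this identity holds for truncated exponentials because $(A,B)^p=0$. If $K$ is a field, then $K((\hbar))$ is a skew field. For $a,b\in K$,
$$a*b-b*a=\hbar\{a,b\}+O(\hbar^2),\qquad\{a,b\}=D_1a\,D_2b-D_2a\,D_1b.$$

Now let $K$ be the field of rational functions over $k$ in indeterminates $\xi^{ij}_\mu$, for $1\le i\le d$, $j\ge0$ and $\mu\in\mathbb N^2$. Set $D_s\xi^{ij}_\mu=\xi^{ij}_{\mu+e_s}$, and put
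$$S_i=\sum_{j\ge0}\xi^{ij}_0\hbar^j.$$

**Lemma 3.1.** *The assignment $x_i\mapsto S_i$ extends to an embedding $\mathbb F\to K((\hbar))$.*

*Proof.* A nonconstant element of $K$ has nonzero bracket with $\xi_0^{ij}$ whenever the pair $(i,j)$ does not occur in it. So the centre of $K((\hbar))$ is $k((\hbar))$, and (F2) applies.

Let $M$ be a full linear matrix, and choose $Y$ with $M(Y)$ invertible. If $A,A'$ are square matrices over a skew field and $A$ is invertible, then $A+cA'$ is singular for only finitely many central $c$. We may therefore replace $Y$ by $\hbar^NY$ for large $N$, and assume $Y\in K[[\hbar]]^d$.

Adjoin to $K$ a second copy of all the indeterminates, obtaining a field $K'$ and a second tuple $S'$. For some $\epsilon\in k^\times$, the matrix $M(Y+\epsilon S')$ is invertible. The coefficients of $Y+\epsilon S'$ and all their derivatives are algebraically independent over $k$. So a differential embedding $K\to K'$ takes $S$ to $Y+\epsilon S'$. Hence $M(S)$ is invertible, and (F1) completes the proof. ∎

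By Lemma 2.1, $f$ is not central. Therefore
$$f(S)=c+\hbar^mu+O(\hbar^{m+1}),\qquad c\in k[\hbar^{\pm1}],\quad u\in K\setminus k.\tag{2}$$

### 3.2. An elimination lemma

Fix a pair $(i,j)$ such that $u$ depends on some $\xi^{ij}_\mu$. Write $\partial_\mu=\partial/\partial\xi^{ij}_\mu$, $u_\mu=\partial_\mu u$ and $D^\mu=D_1^{\mu_1}D_2^{\mu_2}$. Define
$$\theta(g)=\{u,g\},\qquad\mathcal E(g)=\sum_\mu(-1)^{|\mu|}D^\mu(u_\mu g).$$
We shall see that the leading coefficient of a conormal element is killed by both operators. The next lemma reduces these two equations to one of order at most one.

Let $\mathcal P=\bigoplus_{l\ge0}Kh_l$, where $h_l$ stands for the $l$-th derivative of an unknown function of $u$. Every $k$-derivation $\partial$ of $K$ acts on $\mathcal P$ by the Leibniz rule and $\partial h_l=(\partial u)h_{l+1}$. This action is $K$-linear in $\partial$ and respects Lie brackets.

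**Lemma 3.2.** *The $K$-span $U$ of the elements $\theta^r\mathcal E(h_0)$, $r\ge0$, contains $h_0$ or an element $h_1+wh_0$ with $w\in K$.*

*Proof.* Order $\mathbb N^2$ lexicographically, with $e_1\succ e_2$. Say that an element $g$ of $K$ or $\mathcal P$ has order $\preceq\tau$ if $\partial_\mu g=0$ for all $\mu\succ\tau$. We have $[\partial_\mu,D_s]=\partial_{\mu-e_s}$, read as $0$ if $\mu_s=0$. By induction, if $g$ has order $\preceq\tau$, then
$$D^\mu g\text{ has order}\preceq\tau+\mu,\qquad\partial_{\tau+\mu}D^\mu g=\partial_\tau g.\tag{3}$$
Let $\nu$ be the largest index with $u_\nu\ne0$. By (3), $D_1u$ and $D_2u$ are nonzero. If $\nu=0$, then $\mathcal E(h_0)=u_0h_0$ and we are done. Assume $\nu\neq0$.

Every $g\in K$ with $\theta g=0$ has order $\preceq\nu$. Indeed, if its largest index were $\tau\succ\nu$, then (3) would give
$$\partial_{\tau+e_1}\theta g=-D_2u\,\partial_\tau g\ne0.$$
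In particular, $\theta g=0$ implies $\partial_{2\nu}g=0$.

Both $\theta$ and $\partial_{2\nu}$ kill $u$, so they act on $\mathcal P$ coefficientwise. Thus $U$ is finite-dimensional and $\theta$-stable. Let $v$ belong to its reduced echelon basis. All pivot coordinates of $\theta v\in U$ vanish, so $\theta v=0$, and hence $\partial_{2\nu}v=0$. Therefore $U$ is stable under $\partial_{2\nu}$. By (3), it contains
$$\partial_{2\nu}\mathcal E(h_0)=\pm\partial_\nu(u_\nu h_0)=\pm\big(u_\nu^2h_1+(\partial_\nu u_\nu)h_0\big).\qquad∎$$

### 3.3. Reduction modulo $p$

**Proposition 3.3.** *For every sufficiently large prime $p$, we have $c_p\le1$.*

*Proof.* **Step 1: reducing the data.** Choose $e\ge0$ such that $L(S)^{-1}$ has entries in $\hbar^{-e}K[[\hbar]]$, and choose $N>e+|m|$. Let $G$ be obtained from $L(S)^{-1}$ by deleting the terms of degree at least $N$. Then
$$L(S)*G\equiv I\pmod{\hbar^N}.\tag{4}$$
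This congruence involves only the terms of the star product with $r<N+e$.

Choose a finitely generated subring $k_0\subset k$ and a nonzero $q\in k_0[\xi]$ with the following properties.

- The ring $k_0$ contains $1/(N+e)!$ and the coefficients of $L,\rho,\gamma,c$.
- The ring $R=k_0[\xi][1/q]$ contains the coefficients of $G$, the elements $u$ and $1/D_1u$, and the finitely many elements of $K$ in the linear relation given by Lemma 3.2.

The ring $R$ is stable under all $D_s$ and $\partial_\mu$.

For every large prime $p$ there is a homomorphism $k_0\to\overline{\mathbb Z/p}$, into an algebraic closure of $\mathbb Z/p$, that does not kill $q$. Take $p$ larger than all indices $\mu_s$ occurring in the data above. Let $K_p$ be the rational function field over $\overline{\mathbb Z/p}$ in those $\xi^{i'j'}_\mu$ with $\mu_1,\mu_2<p$, and set the other indeterminates equal to zero. Then $D_1,D_2$ act on $K_p$ with $D_s^p=0$, and we get a differential homomorphism $R\to K_p$. We keep the same letters for images under it.

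Let $\mathcal D=K_p((\hbar))$ with the star product. Congruence (4) holds over $\mathcal D$. So $L(S)$ is invertible there, with inverse $G+O(\hbar^{N-e})$, and (2) holds in $\mathcal D$.

**Step 2: $\mathcal D$ has degree $p$.** Let $K_p^0=\ker D_1\cap\ker D_2$. Over the field $\ker D_1$, the operator $D_1$ has one-dimensional kernel and satisfies $D_1^p=0$. So $[K_p:\ker D_1]\le p$, and likewise $[\ker D_1:K_p^0]\le p$. These extensions are purely inseparable, so $[K_p:K_p^0]$ divides $p^2$.

This degree is also the dimension of the noncommutative skew field $\mathcal D$ over its central subfield $Z=K_p^0((\hbar))$. Hence $\mathcal D$ is central simple of degree $p$ over $Z$.

**Step 3: equations for conormal elements.** Let $H\in\mathcal D$ be a nonzero conormal element at $S$, with leading coefficient $g\in K_p$. Since $H$ commutes with $f(S)$, equation (2) gives $\theta g=0$. We claim that also $\mathcal E(g)=0$.

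Let $\mathcal M=\bigoplus_{\mu_1,\mu_2<p}K_p\eta_\mu$, with $D_s\eta_\mu=\eta_{\mu+e_s}$ and the same truncation convention. The star product of the square-zero extension $K_p\oplus\mathcal M$ makes $\mathcal M((\hbar))$ a $\mathcal D$-bimodule. The map $\delta a=\sum_\mu(\partial_\mu a)\eta_\mu$ commutes with $D_1$ and $D_2$. It is therefore a derivation $\mathcal D\to\mathcal M((\hbar))$, and
$$\delta f(S)=\hbar^j\sum_la_{il}*\eta_0*b_l.$$

Define $\int\sum_\mu y_\mu\eta_\mu=\sum_\mu(-1)^{|\mu|}D^\mu y_\mu$, and extend it coefficientwise in $\hbar$. It vanishes on $D_1\mathcal M+D_2\mathcal M$. Integration by parts gives $\int a*y=\int y*a$ for $a\in\mathcal D$ and $y\in\mathcal M((\hbar))$. So by (1),
$$\int H*\delta f(S)=\hbar^j\int\Big(\sum_lb_l*H*a_{il}\Big)*\eta_0=0.$$
By (2), the lowest-order coefficient on the left is $\int g\,\delta u=\mathcal E(g)$. This proves the claim.

**Step 4: uniqueness.** Put $g_0=g$ and $g_{l+1}=D_1g_l/D_1u$. If $\theta g_l=0$, then $D_sg_l=(D_su)g_{l+1}$ for $s=1,2$, and the equality $D_1D_2g_l=D_2D_1g_l$ gives $\theta g_{l+1}=0$. By induction, the map
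$$\textstyle\bigoplus_lRh_l\to K_p,\qquad h_l\mapsto g_l,$$
commutes with $D_1$ and $D_2$. By Step 3 it kills every $\theta^r\mathcal E(h_0)$. Since $g\neq0$, Lemma 3.2 gives
$$D_sg=-w\,(D_su)\,g\qquad(s=1,2),$$
with $w$ independent of $H$.

Thus the leading coefficients of any two nonzero conormal elements $H,H'$ have ratio in $K_p^0$. Subtracting successive multiples of $H$ from $H'$ and using completeness, we get $H'\in ZH$. So $df_S$ has rank at least $p^2-1$ over $Z$.

Split $\mathcal D$ over an algebraic closure of $Z$. Then $S$ becomes a tuple of $p\times p$ matrices at which a Jacobian minor of size $p^2-1$ is nonzero. The Jacobian minors of $\rho L(\Xi)^{-1}\gamma$ are polynomials over $k_0$ divided by powers of $\det L(\Xi)$. So the same minor is nonzero in characteristic zero, and $c_p\le1$. ∎

## 4. Theorem 1 for all large sizes

**Lemma 4.1.** *Let $n,m$ be large and $c_n,c_m\le1$. Then $c_{n+m}\le c_n+c_m$. If equality holds, then either $c_n=c_m=0$, or $c_n=c_m=1$ and $n=m$.*

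*Proof.* Let $\mathcal Y_n$ be the closure of the set of characteristic polynomials of values of $f$ in size $n$. It is irreducible of dimension $n-c_n$. By taking direct sums, multiplication of polynomials maps $\mathcal Y_n\times\mathcal Y_m$ to $\mathcal Y_{n+m}$ with finite fibres. This proves the inequality.

If equality holds, this map is dominant. The roots of $\chi_{n+m}$ then satisfy the same algebraic relations as the roots of $\chi_n$ together with those of an independent copy of $\chi_m$.

Call a minimal algebraically dependent set of roots a *circuit*. If $c_n=0$, the roots of $\chi_n$ contain no circuit. If $c_n=1$, they contain exactly one. It is Galois-invariant, so it consists of all $n$ roots.

The circuits of $\chi_{n+m}$ are therefore one set of size $n$ if $c_n=1$, and the complementary set of size $m$ if $c_m=1$. The Galois group of $\chi_{n+m}$ is transitive on roots and permutes the circuits. Only the stated cases are compatible with this. ∎

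*Proof of Theorem 1.* Choose large primes $p<q$. By Proposition 3.3 and Lemma 4.1, $c_{p+q}\le1$. If $n\ge p+q$ and $c_n\le1$, the lemma gives $c_{n+p}\le1$ and $c_{n+q}\le1$. Hence $c_{ap+bq}\le1$ for all $a,b\ge1$. Every integer greater than $pq$ has this form. ∎

## 5. Identifying the relation

We first need a rational version of Volčič's free Bertini theorem [Vo].

**Lemma 5.1.** *For large $n$, the field $C$ is algebraically closed in $\Lambda_n$.*

*Proof.* Identify $k(t)$ with $k(f)\subset C$. Let $\Omega$ be an algebraic closure of $k(t)$, and put $e=[C:k(f)]$ and $\mathcal R=\mathbb F\otimes_k\Omega$. Over $\Omega\langle x\rangle$, factor into atoms the full matrix
$$L'=\begin{pmatrix}L&\gamma\\\rho&t\end{pmatrix}=M_1\cdots M_r.$$
Note that $\det L'(\Xi)=\det L(\Xi)\,\chi_n(t)$.

The cokernel of $L'$ over $\mathcal R$ is $\mathcal R/(t-f)\mathcal R=\mathbb F\otimes_{k(t)}\Omega$, where $t$ acts on $\mathbb F$ by left multiplication by $f$. The right $\mathbb F\otimes_kk(t)$-module $\mathbb F$ is simple, with endomorphism ring $C$. So the submodules of the cokernel correspond to the ideals of $C\otimes_{k(t)}\Omega\cong\Omega^e$. Its length is therefore $e$.

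The column modules of the products $M_1\cdots M_j$ thus form a chain with at most $e$ strict steps. At every other step, $M_1\cdots M_{j-1}=M_1\cdots M_jG$ for some matrix $G$ over $\mathcal R$. Evaluating at $\Xi$ shows that $\det M_j(\Xi)$ is then a unit in $F_n\otimes_k\Omega$.

This last ring is a localization of a polynomial ring over $\Omega$. By (F5), $\chi_n(t)$ has at most $e$ prime factors in it. Hence
$$\Lambda_n\otimes_{k(t)}\Omega=(F_n\otimes_k\Omega)/(\chi_n(t))$$
has at most $e$ minimal primes. A subfield of $\Lambda_n$ of finite degree $e'$ over $k(f)$ gives $e'$ nonzero orthogonal idempotents in this ring. So $e'\le e$. ∎

Let $W_n$ be the space of rational differentials $\omega=h\,df$ on $\Gamma$, with $h\in C$, such that
$$\sum_ih(P_i)\,d\lambda_i=\operatorname{tr}\big(h(\Xi)\,df_\Xi\big)=0.$$

**Proposition 5.2.** *If $n$ is large and $c_n=c_{2n}=c_{3n}=1$, then $\dim_kW_n=1$.*

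*Proof.* The conormal space at $\Xi$ is a line over $F_n$, spanned by some $H\in\Lambda_n^\times$. Let $\Pi_i$ be the spectral projections of $f(\Xi)$, and write $H=\sum H_i\Pi_i$. Since $d\lambda_i=\operatorname{tr}(\Pi_i\,df)$, the unique linear relation among the $d\lambda_i$ is
$$\sum_iH_i\,d\lambda_i=0.$$
All $H_i$ are nonzero, so any $n-1$ of the $d\lambda_i$ are independent. The ratio of two nonzero forms in $W_n$ takes the same value at the independent generic points $P_1$ and $P_2$, so it is constant. Thus $\dim W_n\le1$. We will rescale $H$ so that it lies in $C$.

Choose a smooth irreducible variety $T$, étale over $\{\det L\ne0\}\subset\mathbb M_n$, on which all $\lambda_i,\Pi_i,H_i^{\pm1}$ are regular. Shrink $T$ so that at every point the $\lambda_i$ are distinct and any $n-1$ of their differentials are independent.

**Step 1: second-order terms.** For $X,Y\in T$ and $V,V'\in\mathbb M_n$, put
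$$f_1(X,Y;V)=-\rho L(X)^{-1}L_1(V)L(Y)^{-1}\gamma,$$
$$f_2(X,Y;V,V')=\rho L(X)^{-1}L_1(V)L(Y)^{-1}L_1(V')L(X)^{-1}\gamma,$$
$$R_{ij}=\operatorname{tr}\big(\Pi_i(X)\,f_1(X,Y;V)\,\Pi_j(Y)\,f_1(Y,X;V')\big),$$
and
$$Q_{X,Y}(V,V')=\operatorname{tr}\big(H(X)f_2(X,Y;V,V')\big)+\sum_{i,j}\frac{H_i(X)R_{ij}}{\lambda_i(X)-\lambda_j(Y)}.\tag{5}$$
This bilinear form does not depend on the numbering of the eigenvalues. So it depends rationally on $(X,Y)\in\mathbb M_n\times\mathbb M_n$.

The equation $\lambda_1(X)=\lambda_1(Y)$ defines a smooth hypersurface in $T\times T$. Let $\Sigma$ be its component containing the diagonal. No other denominator in (5) vanishes identically on $\Sigma$. For $i\ne j$ this is seen on the diagonal, and for $i=j\ne1$ it follows from the independence of $d\lambda_1$ and $d\lambda_i$. On the diagonal, $R_{11}=d\lambda_1(V)\,d\lambda_1(V')$ is a nonzero form. So $Q$ has a simple pole along $\Sigma$, and in particular $Q\ne0$.

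**Step 2: direct sums.** Let $r\in\{2,3\}$, and take general $X_1,\dots,X_r\in T$. Perturb $X_1\oplus\dots\oplus X_r$ by $\epsilon V$, where $V=(V_{ab})$ has zero diagonal blocks. Let $\lambda_{a,i}$ be the eigenvalue of the perturbed value of $f$ that deforms $\lambda_i(X_a)$. It has no term linear in $\epsilon$. By the second-order perturbation formula for simple eigenvalues, the coefficient of $\epsilon^2$ in $\sum_iH_i(X_a)\lambda_{a,i}$ is
$$q_a(V)=\sum_{b\ne a}Q_{X_a,X_b}(V_{ab},V_{ba}).$$
Hence the differentials on $\mathbb M_{rn}$ at the perturbed point satisfy
$$d\lambda_{a,i}=d\lambda_i(X_a)+O(\epsilon),\qquad\sum_iH_i(X_a)\,d\lambda_{a,i}=\epsilon\,dq_a(V)+O(\epsilon^2).$$
The covectors $d\lambda_i(X_a)$ span a space of dimension $r(n-1)$ and involve only diagonal blocks. The $dq_a$ involve only off-diagonal blocks. If the $dq_a$ were independent at some $V$, then all $rn$ differentials $d\lambda_{a,i}$ would be independent over $k((\epsilon))$. This contradicts $c_{rn}=1$. So $q_1,\dots,q_r$ are algebraically dependent.

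**Step 3: the cocycle.** Two algebraically dependent quadratic forms are proportional. So the case $r=2$ gives a nonzero rational function $a$ on $\mathbb M_n\times\mathbb M_n$ with
$$Q_{X,Y}(V,V')=-a(X,Y)\,Q_{Y,X}(V',V).$$
For $r=3$, abbreviate $Q_{ab}=Q_{X_a,X_b}(V_{ab},V_{ba})$, and write $a_{12}=a(X_1,X_2)$ and so on. Then
$$q_1=-a_{12}Q_{21}-a_{13}Q_{31},\qquad q_2=Q_{21}-a_{23}Q_{32},\qquad q_3=Q_{31}+Q_{32}.$$
The forms $Q_{21},Q_{31},Q_{32}$ are nonzero and involve disjoint variables, so they are algebraically independent. The determinant $a_{13}-a_{12}a_{23}$ of this system must therefore vanish. That is,
$$a(X,Y)\,a(Y,Z)=a(X,Z).$$
As in [Sh], fix a general point $Z_0$ and replace $H(X)$ by $H(X)/a(X,Z_0)$. Shrink $T$ accordingly. Now
$$Q_{X,Y}(V,V')+Q_{Y,X}(V',V)=0.$$

**Step 4: the residue.** By (5), the polar part of this identity along $\Sigma$ gives $(H_1(X)-H_1(Y))R_{11}=0$ on $\Sigma$. So $H_1(X)=H_1(Y)$ on $\Sigma$. Differentiating at the diagonal shows that $dH_1$ vanishes on $\ker d\lambda_1$. Hence $H_1$ is algebraic over $k(\lambda_1)$, which means that $H\in\Lambda_n$ is algebraic over $k(f)$. By Lemma 5.1, $H=h(\Xi)$ for some $h\in C$. Then $0\ne h\,df\in W_n$. ∎

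*Proof of Theorem 2.* If $c_m=0$ for one large $m$, then Theorem 1 and Lemma 4.1 give $c_{n+m}=0$ for all large $n$. So $c_n$ is eventually constant.

Suppose its eventual value is $1$. Restricting $\operatorname{tr}(h\,df)=0$ to direct sums gives $W_{n+m}\subset W_n\cap W_m$. The restriction is defined because $h$ is a quotient of elements of $B$, and nonzero elements of $B$ are generically invertible in every large size. By Proposition 5.2, one form $\omega\ne0$ spans $W_n$ for all large $n$.

By Lemma 2.2, $\Gamma$ has genus at most one. Genus one is case (E). In genus zero, partial fractions give
$$\omega=d\psi+\sum_{j=1}^sr_j\frac{d\phi_j}{\phi_j},$$
where $\psi\in C$, $\phi_j\in C\setminus k$, and $r_1,\dots,r_s$ is a $\mathbb Z$-basis of the group generated by the residues of $\omega$. Therefore
$$d\operatorname{tr}\psi(\Xi)+\sum_jr_j\,d\log\det\phi_j(\Xi)=0.$$
Restrict to a general line in $\mathbb M_n$ and take residues. Since the $r_j$ are independent over $\mathbb Z$, no $\det\phi_j(\Xi)$ has a zero or pole on the line. So all these determinants are constant, and then so is $\operatorname{tr}\psi(\Xi)$.

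By direct sums, these constants are multiplicative, respectively additive, in $n$. If a sequence in an abelian group satisfies $\tau_{n+m}=\tau_n+\tau_m$ for all large $n,m$, then $\tau=\tau_{n+1}-\tau_n$ is independent of large $n$, and $\tau_n=n\tau$. So after scaling $\phi_j$ and translating $\psi$, the determinants are $1$ and the trace is $0$. Since $\omega\ne0$, either $s\ge1$ or $\psi\notin k$. This gives (M) or (A).

Conversely, each of (A), (M), (E) gives a nonconstant rational map from $\Gamma$ to $\mathbb G_a$, $\mathbb G_m$ or $\Gamma$ whose values at $P_1,\dots,P_n$ have constant sum in the group. In case (E) this is Lemma 2.2. The invariant differential pulls back to a nonzero element of $W_n$, so $c_n=1$. This form is exact in case (A), has a nonzero residue in case (M), and is regular in case (E). Since $\dim W_n=1$, the cases are mutually exclusive. ∎

## 6. Commutative subfields

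In this section $k$ is again any field of characteristic zero.

**Proposition 6.1.** *Let $\Phi(t)=t^3+a_4t+a_6\in k[t]$. Put $a=x_1$, $b=x_2$, $\kappa=ab-ba$, and*
$$m=\kappa^{-1}(\Phi(a)-b^2),\qquad\alpha=m^2-a-\kappa^{-1}a\kappa,\qquad\beta=m\alpha+b-am.$$
*Then $\alpha\beta=\beta\alpha$ and $\beta^2=\Phi(\alpha)$.*

These formulas are a noncommutative version of the chord construction on a cubic. For $\kappa=1$ and $a_4=0$, they specialize to Dixmier's commuting operators in the Weyl algebra [Di].

*Proof.* Work in $\mathbb F[t]$, and write $z'=\kappa^{-1}z\kappa$. Put $u=t-a$ and $\ell=um+b$. Then
$$bu=ub+\kappa,\qquad b'u'=u'b'+\kappa,\qquad\kappa u'=u\kappa.$$
From $\kappa m=\Phi(a)-b^2$ we get $\kappa(mu+b)=u\kappa m-b\kappa$, so $mu+b=u'm-b'$. Hence
$$\ell u=u(u'm-b')+\kappa,\qquad\ell uu'=uu'(mu'-b').\tag{6}$$

Write $\Phi(t)-\Phi(a)=uq$, where $q=t^2+at+a^2+a_4$. Expanding $\ell^2=\ell um+\ell b$ with (6) gives
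$$\Phi(t)-\ell^2=u(q-mb+b'm)-uu'm^2.$$
Moreover,
$$\kappa(q-mb+b'm)=\kappa q-[\Phi(a),b]=u[q,b]=u\kappa(t+a+a').$$
Therefore
$$\Phi(t)-\ell^2=uu'(t-\alpha).\tag{7}$$
The left side of (7) commutes with $\ell$. Using (6) and cancelling $uu'$, we obtain
$$(mu'-b')(t-\alpha)=(t-\alpha)\ell.\tag{8}$$

Now reduce modulo the left ideal $\mathbb F[t](t-\alpha)$, which meets $\mathbb F$ in $0$. We have $\ell\equiv\beta$. By (8), $0\equiv(t-\alpha)\beta\equiv\beta\alpha-\alpha\beta$. Then $\ell^2\equiv\ell\beta\equiv\beta^2$, and (7) gives $\beta^2=\Phi(\alpha)$. ∎

To show that $k(\alpha,\beta)$ is the whole centralizer, we use direct sums to pass from a small size to a large one.

**Lemma 6.2.** *Let $k$ be algebraically closed. Let $X(s)\in\mathbb M_r$ depend regularly on $s$ in a dense open set $J\subset\mathbb A^1$. Suppose that a fixed rational expression for $f$ is defined at every $X(s)$, with value $sI_r$. Then $[C(f):k(f)]\le r$.*

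*Proof.* Let $U_n\subset\mathbb M_n$ be the domain of the expression. The map $\operatorname{Sym}^n\Gamma\to\operatorname{Sym}^n\mathbb P^1$ induced by $f$ is finite, and its composite with $\sigma_n$ is regular on $U_n$. Since $U_n$ is normal, $\sigma_n$ is regular on all of $U_n$.

Let $Y$ be a direct sum of many copies of one $X(s_0)$, and consider the divisors $\sigma_n(X(s)\oplus Y)$. The set
$$\{P\in f^{-1}(J):P\text{ lies in the support of }\sigma_n(X(f(P))\oplus Y)\}$$
is closed in the irreducible curve $f^{-1}(J)\subset\Gamma$. It maps onto $J$, so it is the whole curve.

Thus for general $s$, all $[C(f):k(f)]$ points of $\Gamma$ above $s$ occur in $\sigma_n(X(s)\oplus Y)$. But $s$ is an eigenvalue of $f(X(s)\oplus Y)$ of multiplicity exactly $r$. ∎

*Proof of Theorem 3.* Clearly 2 implies 1.

Assume 1, and choose $f\in C\setminus k$. Then $k(f)\subset C\subset C(f)$. By Lemma 2.1, $C$ is the function field of a geometrically integral curve with a $k$-point. The field $C\otimes_k\bar k$ embeds in the centralizer of $f$ in the free skew field over $\bar k$. By Lemma 2.2 and Theorem 1, that centralizer has genus at most one. By Riemann–Hurwitz, so does $C$. A smooth projective curve of genus at most one with a rational point is $\mathbb P^1$ or an elliptic curve. This proves 3.

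Assume 3. Upper bounds for $[C(f):k(f)]$ may be checked over $\bar k$, by the embedding just used. Lemma 6.2 with $r=1$ gives $C(x_1)=k(x_1)$.

For an elliptic curve $E:y^2=\Phi(t)$, take $\alpha,\beta$ from Proposition 6.1. Choose $c\in\bar k$ with $c^2=\Phi(1)$, put $z=\Phi(-1)-\Phi(1)-4s$, and evaluate at
$$a=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad b=\begin{pmatrix}c&1\\z&-c\end{pmatrix}.$$
For $z\ne0$ we find
$$\kappa=\begin{pmatrix}0&2\\-2z&0\end{pmatrix},\qquad\kappa^{-1}a\kappa=-a,\qquad m=\begin{pmatrix}0&-2s/z\\-z/2&0\end{pmatrix},\qquad\alpha=sI_2.$$
So $\alpha$ is nonconstant, and $k(\alpha,\beta)\cong k(E)$ has degree $2$ over $k(\alpha)$. Lemma 6.2 gives $[C(\alpha):k(\alpha)]\le2$. Hence $C(\alpha)=k(\alpha,\beta)\cong k(E)$, which proves 2. ∎
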